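# The Dynamical $\Phi^4_4$ Model at Fixed Coupling: Relaxation Time and Continuum Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic quantization equation with cubic drift in its critical dimension four, at a small coupling which is not sent to zero with the lattice spacing. We prove that the relaxation time is comparable to the susceptibility up to the critical point. It therefore diverges as $(\nu-\nu_c)^{-1}|\log(\nu-\nu_c)|^{1/3}$. We also prove that, with the critical mass counterterm and no logarithmic change of time, the stationary solutions converge to a linear stochastic heat equation. Part of the noise in the limit is independent of the driving noise. The proof is non-perturbative. It rests on estimates for a block-spin flow which hold in every external field, and on a sum rule which controls all scales at once.

**Contents.** 1. Introduction. 2. General Framework. 3. Estimates Uniform in the External Field. 4. Summation over the Scales. 5. Application to the Dynamics. A. The Convex Regime.

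## 1 Introduction

The equation
$$\partial_\tau u=\Delta u-\lambda u^3+\sqrt2\,\xi ,\qquad x\in\mathbb R^d,\tag{1.1}$$
with $\xi$ a space-time white noise, is the basic example of stochastic quantization [PW81] and of relaxation near a critical point [HH77]. For $d\le3$ it is subcritical, and its renormalized solutions are well understood [DD03, Hai14, GIP15].

Dappiaggi, Drago, Rinaldi and Zambotti [DDRZ20], who call (1.1) the stochastic $\Phi^3_d$ model, renormalize its correlations to all orders in $\lambda$ and in every dimension. They show that finitely many graphs need renormalization when $d\le3$, and they leave open how their formal series relate to actual solutions. The question is sharpest for $d=4$. There divergent graphs occur at every order, and no solution theory is available for comparison.

This paper determines what happens to (1.1) in $d=4$ when a lattice regularization is removed at a fixed small $\lambda$. We present the results from the side of probability, and then the method from the side of field theory.

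### 1.1 The results, seen from probability theory

Let $\Lambda=(\mathbb Z/L\mathbb Z)^4$, where $L\ge4$ is a power of two. We consider
$$\mathrm d\varphi_\tau=(\Delta\varphi_\tau-\nu\varphi_\tau-\lambda\varphi_\tau^3)\,\mathrm d\tau+\sqrt2\,\mathrm dW_\tau .\tag{1.2}$$
The reversible measure is $\mu\propto e^{-S}\mathrm d\varphi$, where
$$S(\varphi)=\tfrac12\langle\varphi,(-\Delta+\nu)\varphi\rangle+\tfrac\lambda4\sum_x\varphi_x^4 .$$
The susceptibility is $\chi=\sum_x\mu(\varphi_0\varphi_x)$. The spectral gap is the best constant in $\operatorname{gap}\cdot\operatorname{Var}_\mu F\le\mu(|\nabla F|^2)$.

**Theorem 1.1:** *There exist $\lambda_0,c>0$ such that, whenever $0<\lambda\le\lambda_0$ and $1\le\chi\le L^2$,*
$$\frac c\chi\le\operatorname{gap}\le\frac1\chi .$$

Bauerschmidt, Brydges and Slade [BBS14] proved the following for small $\lambda$ and for $\nu$ slightly above the critical point $\nu_c$. Along tori of side $L_0^N$, with $L_0$ any large integer, $\chi$ converges as $N\to\infty$. As $\nu\downarrow\nu_c$ the limit is asymptotic to a positive multiple of $(\nu-\nu_c)^{-1}|\log(\nu-\nu_c)|^{1/3}$. Taking $L_0$ a power of two gives the next statement.

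**Corollary 1.2:** *For small $\lambda$, the upper and lower limits of $1/\operatorname{gap}$ along these tori are both of order $(\nu-\nu_c)^{-1}|\log(\nu-\nu_c)|^{1/3}$ as $\nu\downarrow\nu_c$.*

For the continuum limit, choose $\nu_L$ so that $\chi=L^2$. Along a subsequence, $\nu_L\to\nu_*$ and the stationary solutions of (1.2) converge to a stationary solution $\varphi$ on $\mathbb Z^4$, *cf.* Section 5.2. The number $\nu_*$ is the critical point by [AG83], but we shall not use this. The field $u_\varepsilon(\tau,x)=\varepsilon^{-1}\varphi_{\tau/\varepsilon^2}(x/\varepsilon)$ solves
$$\partial_\tau u_\varepsilon=\Delta_\varepsilon u_\varepsilon-\lambda u_\varepsilon^3-\varepsilon^{-2}\nu_*u_\varepsilon+\sqrt2\,\xi_\varepsilon\q\quad\text{on }\varepsilon\mathbb Z^4 ,$$
where $\xi_\varepsilon$ is the lattice white noise. This is (1.1) with a mass counterterm and with $\lambda$ independent of $\varepsilon$.

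**Theorem 1.3:** *Let $0<\lambda\le\lambda_0$. There are constants $0<\Gamma<1$ and $D\in[\Gamma,1]$ such that $(u_\varepsilon,\xi_\varepsilon)$ converges to $(u,\xi)$, where*
$$u(\tau)=\sqrt2\int_{-\infty}^\tau e^{(\tau-s)D\Delta}\Big(\Gamma\,\xi+\sqrt{\Gamma(1-\Gamma)}\;\xi'\Big)(s)\,\mathrm ds$$
*and $\xi,\xi'$ are independent white noises on $\mathbb R\times\mathbb R^4$. The convergence is in law, for any finite family of times and smooth compactly supported test functions. Moreover $\Gamma\to1$ as $\lambda\to0$.*

The dynamical exponent is thus $z=2$, without logarithmic correction. The non-linearity survives only through $D$, $\Gamma$ and the new noise $\xi'$. In particular, this regularization yields no solution which is a function of $\xi$. The connected four-point function of its limit vanishes, whereas the formal series has a non-zero term of first order.

To our knowledge, both theorems are new. The closest earlier results are of three kinds.

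- *Statics.* Gaussianity of the scaling limits of $\mu$ is due to Aizenman and Fröhlich for $d>4$ [Aiz82, Frö82], and to Aizenman and Duminil-Copin for $d=4$ [ADC21]. For small coupling see [GK85, HT87, BBS14]. These works do not address the dynamics.
- *Relaxation.* Bauerschmidt and Dagallier [BD24] bound the inverse log-Sobolev constant of lattice $\varphi^4$ models in terms of the susceptibility. Their criterion does not give the order $\chi$. For the four-dimensional hierarchical model, Bauerschmidt and Bodineau [BB20] found the gap up to an undetermined power of the logarithm.
- *Critical SPDEs.* Most results let the coupling vanish logarithmically, *e.g.* [CSZ20, CGT24, GR26, DS26]. The fixed-coupling theorem of [CMT25] uses an explicit Gaussian invariant measure. The $\Phi^4_4$ dynamics is raised as a problem in [CSZ24].

We do not treat large $\lambda$, nor massive continuum limits.

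### 1.2 The method, seen from quantum field theory

We give a mass $t$ to the block averages of $\varphi$ at scale $t^{-1/2}$ and follow the resulting Polchinski flow. We use its probabilistic form, stochastic localization [Eld13, BBD24], and differentiate it as in [MS24]. The response of the field to a source is then a martingale $M_t$. Both theorems follow once $M_t$ is shown to fluctuate little, uniformly in the number of scales. Three observations lead to this bound.

First, the connected four-point function is bounded below by $-C\lambda$, in natural units and in every external field. A bounded semiconvex function has a small derivative. Hence the three-point function is $O(\sqrt\lambda)$ in every field, and large fields need no separate treatment.

Second, the inequality of Ding, Song and Sun [DSS23] controls the relevant directions of the flow. The block mass destroys the ferromagnetic structure, but we recover its consequences by a comparison argument.

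Third, a variance $O(\lambda)$ per scale is not summable, so more is needed. The total decrease of the quartic coupling along the flow equals the sum, over all scales, of the squared cubic vertex with two legs at zero momentum. This sum is therefore small. The remaining part of the cubic vertex is irrelevant. This replaces the computation of the running coupling.

Section 2 introduces the flow. Section 3 states the uniform estimates and proves all but one of them, and Section 4 proves the last. Section 5 deduces Theorems 1.1 and 1.3. Appendix A treats the lattice scale.

## 2 General Framework

We assume $1\le\chi\le L^2$ throughout. The graph distance is $|x-z|$. We write $\varphi(f)=\langle\varphi,f\rangle=\sum_x\varphi_xf_x$, and we identify matrices with bilinear forms. For a possibly random $V\colon\Lambda\to\mathbb R$ we set $\|V\|_p^p=\mathbb E\sum_x|V_x|^p$. The norm of a scalar random variable is $\|\cdot\|_{L^p}$.

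### 2.1 Correlation inequalities

Let $\mu^h\propto e^{\varphi(h)}\mu$, let $G^h$ be its covariance, and put $G=G^0$. Let $\omega(k)=2\sum_i(1-\cos k_i)$. We use two known results:
$$0\le G^h(x,z)\le G(x,z)\qquad\text{for all }h\in\mathbb R^\Lambda,\tag{2.1}$$
$$0\le\widehat G(k)\le\min\{\chi,1/\omega(k)\}.\tag{2.2}$$
The first combines the FKG and Ding–Song–Sun inequalities; see [DSS23] and, for $\varphi^4$, [BD24, Sec. 2]. The second is the infrared bound [FSS76].

Let $B$ have diameter at most $r$, with $r\ge1$. Dominating $1_B$ by a heat kernel, we get from (2.2) that
$$\|G1_B\|_\infty\le Cr^2 .\tag{2.3}$$
By (2.1), the centred variable $\varphi(f)-\mu^h(\varphi(f))$ is sub-Gaussian with variance parameter $G(|f|,|f|)$.

Integration by parts gives $\nu\chi+\lambda\sum_x\mu(\varphi_0^3\varphi_x)=1$. The Griffiths and Lebowitz inequalities give $0\le\mu(\varphi_0^3\varphi_x)\le3G(0,0)G(0,x)$. Hence $-C\lambda\le\nu\le1/\chi$, and we may assume $\nu\ge-1/4$.

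### 2.2 Analytic tools

Let $\mathcal L\ge0$ be the operator of the Dirichlet form $\mathcal E(F)=\mu^h(|\nabla F|^2)$. The Helffer–Sjöstrand operator [HS94] is $A=\mathcal L+\nabla^2S$, acting on $L^2(\mu^h;\mathbb R^\Lambda)$. It satisfies $\nabla\mathcal L=A\nabla$ and $G^h(f,f)=\mathbb E\langle f,A^{-1}f\rangle$.

The semigroup of $A$ preserves positivity. So for bounded $w$ we have $|e^{-\tau A}w|\le\|w\|_\infty\nabla e^{-\tau\mathcal L}\varphi(1)$, and therefore $A>0$. We put $\mathcal H(w)=\mathbb E\langle w,Aw\rangle$ and $\operatorname{Var}w=\|w-\mathbb Ew\|_2^2$. For deterministic $f$ and $v$,
$$G^h(f,f)\ge2\langle f,\mathbb Ew\rangle-\mathcal H(w),\tag{2.4}$$
$$\mathcal H(vw)=\mathbb E\langle|v|^2w,Aw\rangle+\sum_{\text{edges }xz}|v_x-v_z|^2\,\mathbb E[w_xw_z].\tag{2.5}$$
Both extend to complex $f,v$. By (2.4), $\mathcal H(w)\ge\|\mathbb Ew\|_2^2/\chi$. The off-diagonal entries of $\nabla^2S$ are non-positive, so the positive and negative parts of $w$ satisfy $\mathcal H(w_\pm)\le\mathcal H(w)$.

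**Lemma 2.1:** *Let $\Pi$ average over dyadic cubes of side $r$, and let $r^2/L^2\le\delta\le1$. Then, for every $h$,*
$$\|(1-\Pi)\mathbb Ew\|_2^2\le C\big(\operatorname{Var}w+\delta^{1/3}\|w\|_2^2+\delta^{-1}r^2\mathcal H(w)\big).$$

*Proof.* We may assume that $w\ge0$, that $\|w\|_2=1$, that $\delta$ is small, and that $\mathcal H(w)\le a:=\delta/r^2$. Put $u=\mathbb Ew$ and $s=r^2\delta^{-1/2}$.

By (2.5), $\mathcal H(e^{ikx}w)\le a+\omega(k)$. Apply (2.4) to $f=e^{ikx}u$, with the trial field $e^{ikx}w/(a+\omega(k))$. This gives
$$\sum_{x,z}u_xu_zG^h(x,z)e^{ik(x-z)}\ge\frac{\|u\|_2^2-\operatorname{Var}w}{a+\omega(k)}.$$
Average over $k$ with weight $e^{-s\omega(k)}$. The heat kernel is positive, so by (2.1) we can then replace $G^h$ by $G$. With the unitary Fourier transform $\widehat u$, we obtain
$$\sum_q|\widehat u(q)|^2\Psi(q)\ge I\,(\|u\|_2^2-\operatorname{Var}w),$$
where
$$\Psi(q)=L^{-4}\sum_k\widehat G(k)e^{-s\omega(q-k)},\qquad I=L^{-4}\sum_k\frac{e^{-s\omega(k)}}{a+\omega(k)}\ge\frac cs .$$

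By (2.2), $\widehat G\le(a+\omega)^{-1}+a\widehat G(a+\omega)^{-1}$. The second term contributes at most $Ca\log(2/as)\le C\delta^{1/3}I$ to $\Psi(q)$. The contribution of the first term is the Fourier transform of a positive function, so it is at most $I$. It is at most $I/4$ when $\omega(q)\ge C_0/s$ with $C_0$ large, as one sees by splitting the sum at $\omega(k)=C_0/4s$.

Hence the modes of $u$ with $\omega(q)\ge C_0/s$ have squared norm at most $C(\operatorname{Var}w+\delta^{1/3})$. On the other modes, $1-\Pi$ has squared norm at most $Cr^2/s=C\delta^{1/2}$. ∎

### 2.3 The flow

Let $n$ be the least integer with $4^n\ge\chi$, and let $\Pi_j$ average over dyadic cubes of side $2^j$. Define $R_t$ by affine interpolation of
$$R_0=0,\qquad R_{4^{-j}}=4^{-j}\Pi_j\quad(0\le j\le n),\qquad R_t=t\quad(t\ge1).$$
Let $j(t)$ be the largest $j\le n$ with $t\le4^{-j}$, and let $j(t)=0$ for $t\ge1$. Put
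$$\ell_t=2^{j(t)},\qquad P_t=\Pi_{j(t)},\qquad\sigma_t=t+4^{-n}.$$
We call the cubes of $P_t$ the *$t$-blocks*. The following properties are immediate.

- $1/4\le\sigma_t\ell_t^2\le3$ for $t\le2$.
- $R_t1=t$, $R_t=R_tP_t$, and $P_t\le\dot R_t\le\frac43P_t$.
- $R_t$ and $\dot R_t$ have range at most $8\ell_t$, and absolute row sums at most $t$ and $2$ respectively.
- $R_t\ge t\,\Pi_{j(t)+1}$ if $j(t)<n$.

For $y\in\mathbb R^\Lambda$, let $\mu_t^y\propto\exp(-\frac12\langle\varphi,R_t\varphi\rangle+\varphi(y))\,\mu$, with log-partition function $\mathcal W_t(y)$. We denote its first four cumulant tensors by $m_t,\Sigma_t,T_t,Q_t$. For fixed $\Lambda$, the cumulants of order at least two are bounded uniformly in $y$. Indeed, the potential is a bounded perturbation of a uniformly convex one.

Given a starting point $(s,y)$ and a Brownian motion $\mathsf B$, we solve
$$\mathrm dy_t=\dot R_t\,m_t(y_t)\,\mathrm dt+\dot R_t^{1/2}\mathrm d\mathsf B_t .$$
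We recall the standard description of this process [BBD24]. It has the form $y_t=y+(R_t-R_s)\varphi+\xi_t$. Here $\varphi$ has law $\mu_s^y$, and $\xi_t$ is an independent centred Gaussian with covariance $R_t-R_s$. Given the path up to time $t$, the law of $\varphi$ is $\mu_t^{y_t}$.

Let $J_{s,t}=\partial y_t/\partial y$, so that $\partial_tJ=\dot R\Sigma J$. For a source $f$ we set
$$X_t=J_{s,t}f,\qquad M_t=\Sigma_tX_t,\qquad U_t=T_t(X_t,\cdot,\cdot).$$
The function $\mathcal W$ solves
$$\partial_t\mathcal W=-\tfrac12\operatorname{tr}(\dot R\Sigma)-\tfrac12\langle m,\dot Rm\rangle .$$
Differentiating in $y$ and applying Itô's formula gives
$$\mathrm dX_t=\dot R_tM_t\,\mathrm dt,\qquad\mathrm dM_t=U_t\dot R_t^{1/2}\mathrm d\mathsf B_t,\tag{2.6}$$
$$\Sigma_s=\mathbb E\Sigma_t+\int_s^t\mathbb E[\Sigma_u\dot R_u\Sigma_u]\,\mathrm du,\tag{2.7}$$
$$T_s(f_1,f_2,f_3)=\mathbb E\,T_t(Jf_1,Jf_2,Jf_3),\tag{2.8}$$
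$$Q_s(f^{\otimes4})=\mathbb E\,Q_t(X_t^{\otimes4})+3\int_s^t\|\dot R_u^{1/2}U_uX_u\|_2^2\,\mathrm du .\tag{2.9}$$

By Lemma A.1, $M_t$ and $X_t/t$ converge in $L^2$ to a limit $M_\infty$, uniformly in $y$. Also $y_t/t\to\varphi$. Differentiating $\mathbb EF(y_t/t)$ in $y$ and letting $t\to\infty$, we obtain
$$\operatorname{Cov}_{\mu_s^y}(F,\varphi(f))=\mathbb E\langle\nabla F(\varphi),M_\infty\rangle .\tag{2.10}$$
This holds for $F\in C_c^\infty$, and by density on the domain of the Dirichlet form.

## 3 Estimates Uniform in the External Field

Let $\gamma=1/100$ and $\rho_t(x,z)=c_0\sqrt{\sigma_t}\,|x-z|$. We use the weighted norms
$$\|\Sigma\|_{(t)}=\max_x\sum_z|\Sigma(x,z)|e^{\rho_t(x,z)},\qquad[a]_{t,x}=\max_z|a_z|e^{-\gamma\rho_t(x,z)} .$$

**Theorem 3.1:** *There are absolute constants $c_0,C_1>0$ with the following property. For every $\eta>0$ and all sufficiently small $\lambda$, with $\beta=\lambda^{1/3}$, the following bounds hold for all $t\in[0,2]$ and all $y$.*

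*(a)* $\|\Sigma_t\|_{(t)}\le C_1/\sigma_t$.

*(b)* $|T_t(a,c,\delta_x)|\le\beta\,\sigma_t^{-5/2}[a]_{t,x}[c]_{t,x}$.

*(c) If $B$ is a $t$-block and $|f|\le\sigma_t1_B$, the flow started at $(t,y)$ satisfies*
$$\|e^{\gamma\rho_t(\cdot,B)}(M_\infty-M_t)\|_4\le\eta\,\ell_t .$$

The proof occupies this section and the next. We write $C_*$ for absolute constants which do not depend on $C_1$. The constants $C,c$ may depend on $C_1$, and further dependences appear as subscripts. We fix first $c_0$, then $C_1$, then the auxiliary parameters, then $\eta$, which we may decrease. The coupling $\lambda$ is fixed last. No constant depends on $L,\nu,t$ or $y$.

Lemma A.1 proves the theorem for $t\in[1,2]$. For $t<1$, put $t^+=t+\delta_1\sigma_t$, where $\delta_1$ is a small multiple of $1/C_1$. Since $\sigma_t\ge4^{-n}$, it suffices to **assume (a)–(c) on $[t^+,2]$ and to prove them at $t$**.

**Step 1 – Rough propagation.** Let $N(s)=\sup_y\|\Sigma_s\|_{(t^+)}$. By (2.7),
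$$N(s)\le C_1/\sigma_{t^+}+C_*\int_s^{t^+}N(u)^2\,\mathrm du .$$
Hence $N(s)\le2C_1/\sigma_s$ on $[t,t^+]$. It follows that $J_{s,t^+}$ and its transpose are bounded in $\|\cdot\|_{(t^+)}$. Then (2.8) gives (b) on $[t,t^+]$, with $C\beta$ in place of $\beta$.

Let $t\le s\le u\le2$ with $\sigma_u\le K\sigma_s$, and start the flow at $s$. By Gronwall's lemma, $J_{s,u}$ and its transpose have $\|\cdot\|_{(s)}$-norm at most $C_K$. Moreover
$$\langle a,\dot R_ua\rangle\le C\ell_u^{-4}\Big(\sum_z|a_z|\Big)^2 .\tag{3.1}$$
So (2.6), (b) and the Burkholder inequality give
$$\|M_u(z)-M_s(z)\|_{L^4}\le C_K\beta\,\sigma_s^{-1}[f]_{s,z}.\tag{3.2}$$
If $|f|\le1_B$ for an $s$-block $B$, the same difference is pathwise at most $C_K\sigma_s^{-1}e^{-\rho_s(z,B)}$. The geometric mean of the two bounds is
$$\|M_u(z)-M_s(z)\|_{L^4}\le C_K\sqrt\beta\,\sigma_s^{-1}e^{-\rho_s(z,B)/2}.\tag{3.3}$$

To extend (c) to $s\in[t,t^+]$, we bound $M_{t^+}-M_s$ by (3.3). For $M_\infty-M_{t^+}$, we split $X_{t^+}$ over $t^+$-blocks and apply (c) at time $t^+$ to each piece. The sum converges because $|X_{t^+}|\le C\sigma_se^{-\rho_{t^+}(\cdot,B)}$.

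Thus (a)–(c) hold on all of $[t,2]$, with the constants $2C_1$, $C\beta$ and $C\eta$. At time $t$, the bounds (a) and (c) even hold with the stronger weight $\rho_{t^+}$. We call these statements the *rough bounds*. It remains to restore the constants.

**Step 2 – The Jacobian.** Let $s\ge t$ and $K\ge10^4$. Define $s'$ by $\sigma_{s'}=K\sigma_s$, and suppose $s'\le1$. From now on, unprimed symbols refer to time $s$ and primed symbols to time $s'$, and $J=J_{s,s'}$. By (2.6),
$$Jf=f+(R'-R)\Sigma f+Zf,\qquad Zf=\int_s^{s'}\dot R_u(M_u-M_s)\,\mathrm du .\tag{3.4}$$
The last two terms are constant on $s'$-blocks. We bound the maximum over blocks by a sum, and use (3.2), (3.3) and $\gamma\rho'\ge\rho$. If $\lambda$ is small in terms of $K$, this yields
$$\big\|[Jf]_{s',z}\big\|_{L^4}\le CK[f]_{s,z}.\tag{3.5}$$
For $|f|\le1_B$ it also yields
$$\big\|[Zf]_{s',z}\big\|_{L^4}\le C_K\sqrt\beta\,e^{-\rho(z,B)/2},\qquad\big\|[Jf]_{s',z}\big\|_{L^4}\le CKe^{-\rho(z,B)/2}.\tag{3.6}$$
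Here $C$ does not depend on $K$.

**Step 3 – Proof of (b).** Let $s\in[t,1]$, and let $|f|\le\sigma$ be supported in a ball of radius $N\ell$. Consider $\psi(a)=\Sigma_s^{y+af}(f,f)$ for $a\in\mathbb R$.

The rough bounds give $0\le\psi\le C_N\ell^2$. They also give $\|X_1\|_4\le\|f\|_4+C\|M_\infty\|_4\le C_N\ell$. Dropping the positive term in (2.9) and using Lemma A.1, we find
$$\psi''\ge-C_N\lambda\ell^4 .$$
By Taylor's formula, $0\le\psi\le A_0$ and $\psi''\ge-A_2$ on $\mathbb R$ imply $|\psi'|^2\le2A_0A_2$. After polarization we obtain
$$|T_s(f_1,f_2,f_3)|\le C_N\sqrt\lambda\,\ell^3\tag{3.7}$$
whenever the $f_i$ are bounded by $\sigma$ and supported in the ball.

Let $\beta(s)$ be the best constant in (b) at time $s$, uniformly in $y$. Take $[a]_{s,x},[c]_{s,x}\le1$ and put $b=(J-1)\delta_x$. By (2.8),
$$T_s(a,c,\delta_x)=\mathbb E\,T'(Ja,Jc,\delta_x)+\mathbb E\,T'(Ja,Jc,b).$$
By (3.5), the first term is at most $CK^{-1/2}\beta(s')\sigma^{-5/2}$.

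For the second term, note that $b$ is constant on $s'$-blocks. Hence $|b|\le C_K\ell^{-4}e^{-\rho(\cdot,x)}$, while $|Ja|,|Jc|\le C_Ke^{\gamma\rho(\cdot,x)}$. Restrict all three functions to the ball of radius $N\ell$ about $x$. Since $\rho'\ge2\rho$, the error is at most $C_Ke^{-cN}\beta(s')\sigma^{-5/2}$. By (3.7) at time $s'$, the restricted term is at most $C_{K,N}\sqrt\lambda\,\sigma^{-5/2}$.

Choosing $K$ and then $N$, we get
$$\beta(s)\le\tfrac12\beta(s')+C\sqrt\lambda .$$
If instead $s'>1$, then (2.8) and Lemma A.1 give $\beta(s)\le C\sqrt\lambda$ directly. By iteration, $\beta(t)\le C\sqrt\lambda\le\beta$.

**Step 4 – Comparison with the ferromagnet.**

**Lemma 3.2:** *For every $s\in[t,1]$ and every $y$ there is a field $h$ with the following property. Let $|f|\le\sigma$ be supported in a ball of radius $N\ell$. Put*
$$u=\Sigma_s^yf,\qquad g=f-Ru,\qquad w=(A+\sigma)^{-1}(g+\sigma u),$$
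*where $A$ refers to $\mu^h$. Then*
$$\|u-G^hg\|_\infty\le C_N\beta,\qquad\|w-u\|_2\le C_N\eta\,\ell^2 .$$

*Proof.* Let $v$ minimize the convex function $\frac12\|v\|_2^2+\mathcal W_0(y-R^{1/2}v)$. Then $h=y-R^{1/2}v$ solves $h+Rm_0(h)=y$. The flow started at $(0,h)$ therefore has $y_s=y+\zeta$, where
$$\zeta=R(\varphi-\mathbb E\varphi)+\xi_s,\qquad\varphi\sim\mu^h .$$
The field $\zeta$ is constant on blocks. By (2.3) and sub-Gaussianity, $\|[\zeta]_{s,x}\|_{L^4}\le C\sigma^{3/2}$.

Write $m_s(y+\zeta)=m_s(y)+\Sigma_s^y\zeta+r$. The rough bounds give
$$\|m_s(y+\zeta)_x-m_s(y)_x\|_{L^2}\le C\sigma^{1/2},\qquad\|r_x\|_{L^2}\le C\beta\sigma^{1/2},\tag{3.8}$$
$$\|(\Sigma_s^{y+\zeta}f-u)_x\|_{L^2}\le C\beta\sigma^{-1}[f]_{s,x}.\tag{3.9}$$
Condition on $\zeta$, and recall that $\xi_s$ is independent of $\varphi$. For any $F(\varphi)$ we get
$$\operatorname{Cov}(F,\varphi(g))=\mathbb E\operatorname{Cov}_{\mu_s^{y+\zeta}}(F,\varphi(f))+\operatorname{Cov}(F,\langle r,f\rangle).\tag{3.10}$$

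Take first $F=\varphi_x$. Since $r$ is a function of $\zeta$, we may replace $\varphi_x$ by $m_s(y+\zeta)_x$ in the last term. That term is then at most $C\beta\sigma\|f\|_1\le C_N\beta$. With (3.9), this proves the first claim.

Take next $F=(\mathcal L+\sigma)^{-1}\varphi(g+\sigma u)-\varphi(u)$. Then $\nabla F=w-u$, and
$$\mathcal E(F)+\sigma\operatorname{Var}F=\operatorname{Cov}(F,\varphi(g))-\mathbb E\langle\nabla F,u\rangle .$$
By (3.10) and (2.10), the right side equals
$$\mathbb E\langle\nabla F,M_\infty-u\rangle+\operatorname{Cov}(F,\langle r,f\rangle),$$
where $M$ is started at $(s,y+\zeta)$. The rough bound (c) and (3.9) give $\|M_\infty-u\|_2\le C_N\eta\ell^2$. Also $\|\langle r,f\rangle\|_{L^2}\le C_N\beta\sigma^{1/2}\ell^2$. The Cauchy–Schwarz inequality proves the second claim. ∎

**Step 5 – Proof of (a).** Here $s=t$. Every random field $v$ satisfies
$$\sigma\|v\|_2^2\le C_*\big(\mathcal H(v)+\mathbb E\langle v,Rv\rangle+\sigma\operatorname{Var}v\big).\tag{3.11}$$
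If $j(t)<n$ and $\ell/L$ is small, this follows from $R\ge t\,\Pi_{j(t)+1}$ and from Lemma 2.1 with a small absolute $\delta$. Otherwise $\sigma\chi\le C_*$, and it follows from $\mathcal H(v)\ge\|\mathbb Ev\|_2^2/\chi$.

Let $|f|\le\sigma1_B$, and take $u,g,w$ from Lemma 3.2. Then
$$(A+R)w=f+(\sigma-R)(u-w).$$
Test this equation against $e^{2\psi}w$, where $\psi=\min\{8\rho(\cdot,B),N\}$. By (2.5) and the finite range of $R$, commuting $e^\psi$ through $A+R$ costs at most an absolute multiple of $c_0\sigma\|e^\psi w\|_2^2$. We fix $c_0$ so small that (3.11) absorbs this cost, and so that Lemma A.1 applies. Since $\operatorname{Var}(e^\psi w)\le e^{2N}\|w-u\|_2^2$, we obtain
$$\|e^\psi u\|_2\le(C_*+C_N\eta)\,\ell^2 .$$

Take $K=10^4$. Below, $o(1)$ denotes a quantity which is as small as we wish once $N$ is large and then $\eta,\lambda$ are small. Where $\psi=N$, we use the rough bound $|u|\le Ce^{-\rho(\cdot,B)}$. This gives
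$$|P'u|\le C_*e^{-8\rho(\cdot,B)}+o(1)\,e^{-\rho(\cdot,B)/2}.\tag{3.12}$$
The same bound holds for $g/\sigma$. Hence Lemma 3.2, (2.1) and (2.3) give $\|u\|_\infty\le C_*$.

Next, $u=\mathbb E[\Sigma'Jf]$ because $M$ is a martingale. Insert (3.4) and use (3.6), (3.12) and (a) at time $s'$. The result is
$$|u|\le C_*C_1e^{-8\rho(\cdot,B)}+o(1).$$
If $s'>1$, then $P'=1$ and this bound is already contained in (3.12). The geometric mean of our two bounds on $u$ is
$$|u|\le C_*\sqrt{C_1}\,e^{-4\rho(\cdot,B)}+o(1).$$

Fix $x$, and apply this with $f=\sigma1_B\operatorname{sign}\Sigma(x,\cdot)$ to the blocks within distance $N_1\ell$ of $x$. For the other blocks, use the rough bound with the stronger weight $\rho_{t^+}$. Then
$$\sigma\|\Sigma_t\|_{(t)}\le C_*\sqrt{C_1}+C_{N_1}\,o(1)+Ce^{-cN_1}.$$
We fix $C_1$ with $C_*\sqrt{C_1}+2\le C_1$, then $N_1$, and then the remaining parameters. This proves (a).

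## 4 Summation over the Scales

It remains to prove (c). We start the flow at $(t,y)$ with $|f|\le\sigma_t1_B$. The rough bounds give $\|M_\infty\|_4\le C\ell_t$. We shall show that
$$\|M_\infty-M_t\|_4^4\le C\beta^{1/2}\ell_t^4 .\tag{4.1}$$
This suffices. Hölder's inequality interpolates between (4.1) and the rough bound (c) with weight $\rho_{t^+}$. It bounds the left side of (c) by $C\beta^c\ell_t$, which is at most $\eta\ell_t$ for small $\lambda$.

### 4.1 Regions without mass

Let $P_s^{(p)}=\Pi_{\max\{j(s)-p,0\}}$. We call $(s,y)$ *$(p,\delta)$-flat at $x$* if
$$\sigma_s\ge4^{-n}/\delta\qquad\text{and}\qquad\big[\sigma_sP_s^{(p)}\Sigma_s^y1-1\big]_{s,x}\le\delta .$$
This says that the external field generates almost no mass near $x$. We write $\mathbb B_N$ for the ball of radius $N\ell_s$ about $x$.

**Lemma 4.1:** *Given $N$ and $\epsilon>0$, there exist $p$ and $\delta$ such that the following holds for small $\eta,\lambda$. If $s\in[t,1]$ and $(s,y)$ is $(p,\delta)$-flat at $x$, then the field $h$ of Lemma 3.2 satisfies*
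$$\sum_{z,z'\in\mathbb B_N}|G-G^h|(z,z')\le\epsilon\,\ell^6 .$$

*Proof.* Let $b=1_{\mathbb B_N}$. By (2.1), the sum equals $G(b,b)-G^h(b,b)$.

Let $v$ be $(-\Delta_{\mathbb Z^4})^{-1}b$, smoothly cut off between the radii $N_1\ell/2$ and $N_1\ell$. All balls used here fit in the torus when $\delta$ is small. Standard Green function bounds give $|v|\le C_N\ell^2$ and $|\nabla v|\le C_N\ell$. The function $b+\Delta v$ is supported in the annulus. There $|b+\Delta v|\le C_NN_1^{-4}$ and $|v|\le C_N\ell^2N_1^{-2}$. By (2.2), $G(\Delta v,\Delta v)\le\|\nabla v\|_2^2$. With (2.3) we obtain
$$G(b,b)\le2\langle b,v\rangle-\|\nabla v\|_2^2+C_N\ell^6/N_1 .\tag{4.2}$$
Fix $N_1$ so that the last term is at most $\epsilon\ell^6/2$.

Apply Lemma 3.2 to $f=\sigma1_{\mathbb B_{N_2}}$. Recall that $R=RP^{(p)}$ and $R1=s$. By flatness and the decay of $\Sigma$, both $P^{(p)}u-1$ and $g/\sigma$ are as small as we wish on $\mathbb B_{2N_1}$, once $N_2$ is large and $\delta$ is small.

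We have $Aw=g+\sigma(u-w)$. Hence $\|w\|_2^2+\ell^2\mathcal H(w)\le C_{N_2}\ell^4$. Lemma 2.1, used with the parameter $2^{-p}$, gives
$$\|(1-P^{(p)})u\|_2^2\le C_{N_2}(\eta^2+2^{-p/3})\ell^4 .$$
If $p\ge j(s)$, the left side is zero. So $w-1$ and $Aw/\sigma$, restricted to $\mathbb B_{2N_1}$, have $\|\cdot\|_2$-norms which are arbitrarily small multiples of $\ell^2$.

Now use the trial field $vw$ in (2.4), and compute its energy by (2.5). This gives
$$G^h(b,b)\ge2\langle b,v\rangle-\|\nabla v\|_2^2-\epsilon\ell^6/2 .$$
Comparison with (4.2) concludes the proof. ∎

### 4.2 The irrelevant part of the cubic vertex

We measure the symmetric matrix $U_s$ in three ways:
$$\mathsf u_s(x)=\sigma^{3/2}\sum_z|U_s(x,z)|\,e^{\gamma\rho(x,z)},$$
$$\mathsf v_s(x)=\sigma^{3/2}\sum_z|(PU_s)(x,z)|\,e^{\gamma\rho(x,z)},\qquad\mathsf z_s(x)=\sigma^{3/2}|(PU_s1)(x)| .$$
Let $\mathbb E_s$ be the conditional expectation at time $s$. For a random field $a$, put
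$$\langle\!\langle a\rangle\!\rangle_x^2=\ell^{-4}\sum_ze^{-4\gamma\rho(x,z)}\,\mathbb E_s\,a_z^2 .$$

**Lemma 4.2:** *For every $K\ge10^4$ there are $p,\delta$ such that, for small $\eta,\lambda$ and $t\le s<s'\le1$,*
$$\mathsf u_s(x)\le CK^{-1/2}\big(\mathbb E_s\mathsf u'(x)^2\big)^{1/2}+C_K\langle\!\langle\mathsf v'\rangle\!\rangle_x .\tag{4.3}$$
*If $(s,y_s)$ is $(p,\delta)$-flat at $x$, then also*
$$\mathsf v_s(x)\le CK^{-1/4}\langle\!\langle\mathsf v'\rangle\!\rangle_x+C_K\langle\!\langle\mathsf z'\rangle\!\rangle_x .\tag{4.4}$$

*Proof.* All expectations in this proof are conditional on time $s$. By (2.8), $U_s(a,c)=\mathbb E_sU'(Ja,Jc)$. If $a=P'a$, then
$$|U'(a,c)|\le(K\sigma)^{-3/2}\sum_z|a_z|\,[c]_{s',z}\,\mathsf v'(z).\tag{4.5}$$

To prove (4.3), take $[c]_{s,x}\le1$ and split $J\delta_x=\delta_x+b$ as in Step 3. The part with $\delta_x$ is at most $(K\sigma)^{-3/2}\mathsf u'(x)[Jc]_{s',x}$, and (3.5) gives the first term. The part with $b$ is handled by (4.5).

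We turn to (4.4).

*Decomposition.* Let $B$ be a block with $\rho(x,B)\le8\log K$, and let $|c|\le1_B$. We claim that $Jc=v+r$, with the following properties.

- The function $v=P'v$ is known at time $s$, and is supported where $\rho(\cdot,B)\le2\log K+C$.
- $|v|\le CK$, and $\|v(\cdot+q)-v\|_4\le CK(\log K)(|q|+\ell')$ for every $q\in\Lambda$.
- $\|[r]_{s',z}\|_{L^4}\le Ce^{-\rho(z,B)/2}$.

Put $g=c-R\Sigma c$, so that $|g|\le Ce^{-\rho(\cdot,B)}$. Let $v=\vartheta R'Gg$. Here $\vartheta$ is a cutoff which is constant on $s'$-blocks, varies on scale $\ell$, and equals one where $\rho(\cdot,B)\le2\log K$.

By (2.3), $|Gg|\le C\ell^2$. By (2.2) and the Sobolev inequality, $\|\nabla Gg\|_4\le C\|g\|_2\le C\ell^2$. These two bounds give the properties of $v$. By (3.4),
$$r=g+(1-\vartheta)R'\Sigma c+\vartheta R'(\Sigma c-G^hg)+\vartheta R'(G^h-G)g+Zc .$$
The first two terms are at most $Ce^{-\rho(\cdot,B)/2}$. The third is at most $CK\beta$ by Lemma 3.2. The fourth is at most $C_K(\epsilon+e^{-cN})$ by Lemma 4.1 and (2.3). With suitable $N,\epsilon$, both are at most $K^{-1}$, which suffices on the support of $\vartheta$. The last term is covered by (3.6). This proves the claim.

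*Near blocks.* Let $B_x$ be the block of $x$. Write $J1_{B_x}=v_1+r_1$ and $Jc=v_2+r_2$, and note that $r_1=P'r_1$. We estimate $\sigma^{3/2}\ell^{-4}\,\mathbb E_sU'(v_1+r_1,v_2+r_2)$.

By (4.5), (3.6) and Hölder's inequality, the terms containing a remainder contribute at most
$$CK^{-1/2+4\gamma}(\log K)^C\langle\!\langle\mathsf v'\rangle\!\rangle_x .\tag{4.6}$$
For the main term, the symmetry of $\bar U=P'U'P'$ gives the identity
$$U'(v_1,v_2)=\langle v_1v_2,P'U'1\rangle-\tfrac12\sum_{z,z'}\bar U(z,z')\big(v_1(z)-v_1(z')\big)\big(v_2(z)-v_2(z')\big).$$
The first part contributes at most $C_K\langle\!\langle\mathsf z'\rangle\!\rangle_x$.

For the second part, set $o_i(z)=\max_{z'}e^{-\gamma\rho'(z,z')/2}|v_i(z)-v_i(z')|$. The decomposition gives $\|o_i\|_4\le CK^{1/2}\ell\log K$. By symmetry, we may restrict $z$ to the support of $v_1$ at the cost of a factor two. The second part is then at most
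$$C(K\sigma)^{-3/2}\sum_{z\in\operatorname{supp}v_1}o_1(z)\,o_2(z)\,\mathsf v'(z).$$
By Hölder's inequality, its contribution is again bounded by (4.6).

There are $O(\log^4K)$ near blocks, and each has weight $e^{\gamma\rho}\le CK^{8\gamma}$ in $\mathsf v_s(x)$. Since $12\gamma<1/4$, their total obeys (4.4).

*Far blocks.* By (4.5) and (3.6), any block $B$ contributes at most $CK^{1/2}e^{-\rho(x,B)/4}\langle\!\langle\mathsf v'\rangle\!\rangle_x$ before weighting. The weighted sum over $\rho(x,B)>8\log K$ is at most $CK^{-1/2}\langle\!\langle\mathsf v'\rangle\!\rangle_x$. ∎

### 4.3 Flatness holds at most scales

Let $\alpha_s=P_sM_s$, and define
$$e_s(x)=[X_s/\sigma_s-\alpha_s(x)]_{s,x}+[P_s^{(p)}M_s-\alpha_s(x)]_{s,x},\qquad d_s(x)=[\alpha_{s'}-\alpha_s(x)]_{s,x}.$$
We set $d_s=0$ if $s'>1$. The rough bounds give
$$|M_s|\le C(|\alpha_s|+e_s),\qquad\mathsf u_s,\mathsf v_s,\mathsf z_s\le C\beta(|\alpha_s|+e_s).\tag{4.7}$$
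Since $M_s=\Sigma_sX_s$, they also give the implication
$$e_s(x)<c\,\delta|\alpha_s(x)|\ \text{ and }\ \sigma_s\ge4^{-n}/\delta\quad\Longrightarrow\quad(s,y_s)\text{ is }(p,\delta)\text{-flat at }x.\tag{4.8}$$

The inequality $(a+b)^4\ge a^4+4a^3b+b^4/3$ shows that any martingale $(V_0,V_1)$ satisfies
$$\|V_1-V_0\|_4^4\le3\big(\|V_1\|_4^4-\|V_0\|_4^4\big).\tag{4.9}$$

**Lemma 4.3:** $\displaystyle\int_t^1\big(\|e_s\|_4^4+\|d_s\|_4^4\big)\frac{\mathrm ds}{\sigma_s}\le C_{K,p}\,\ell_t^4$.

*Proof.* Let $j_0=j(t)$. Put $Y_j=\Pi_jM_{4^{-j}}$ for $0\le j\le j_0$, and put $Y_{j_0+1}=0$. Let $\mathsf D_j=Y_j-Y_{j+1}$. As $j$ decreases from $j_0$, $Y_j$ is a martingale on the product of the probability space and $\Lambda$. By (4.9),
$$\sum_j\|\mathsf D_j\|_4^4\le3\|M_1\|_4^4\le C\ell_t^4 .$$

Let $j=j(s)$, and choose $p'=p'(K,p)\ge p$ with $j(s')\ge j-p'$. Each of $\alpha_s$, $\alpha_{s'}$ and $P_s^{(p)}M_s$ is a conditional expectation of $Y_{\max\{j-p',0\}}$, for a $\sigma$-field which measures $Y_{j+1}$. So its $\|\cdot\|_4$-distance from $Y_{j+1}$ is at most $\sum_{j-p'\le i\le j}\|\mathsf D_i\|_4$.

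For the same reason, $\|\dot R_uM_u-Y_{i+1}\|_4\le C\|\mathsf D_i\|_4$ when $j(u)=i$. Integrating (2.6), we find
$$\|(X_s-f)/\sigma_s-Y_{j+1}\|_4\le C\sum_{i\ge j}4^{j-i}\|\mathsf D_i\|_4+C4^{j-j_0}\ell_t .$$
Also $|f|/\sigma_s\le C4^{j-j_0}1_B$. Finally, $\mathsf D_i$ is constant on cubes of side $2^i$, and so
$$\|Y_{j+1}(\cdot+q)-Y_{j+1}\|_4\le C\sum_{i>j}(2^{-i}|q|)^{1/4}\|\mathsf D_i\|_4 .$$

Bound the weighted maxima in $e_s$ and $d_s$ by weighted sums over block translations. The preceding estimates give
$$\|e_s\|_4+\|d_s\|_4\le C_{K,p}\Big(\sum_{i\ge j-p'}2^{(j-i)/4}\|\mathsf D_i\|_4+4^{j-j_0}\ell_t\Big).$$
Each set $\{s\le1:j(s)=j\}$ has bounded measure for $\mathrm ds/\sigma_s$. Young's inequality concludes the proof. ∎

### 4.4 The sum rule and the proof of (4.1)

Consider the function $a\mapsto T_t^{y+af}(f,f,f)$. By (b), it is bounded by $C\beta\ell_t^3$. Its second derivative is a fifth cumulant of $\varphi(f)$. By (a), this variable is sub-Gaussian with variance parameter $C\ell_t^2$, so the cumulant is at most $C\ell_t^5$.

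Landau's inequality gives $|Q_t(f^{\otimes4})|\le C\beta^{1/2}\ell_t^4$. Inserting this and Lemma A.1 in (2.9), we obtain the sum rule
$$\int_t^1\|P_sU_sX_s\|_2^2\,\mathrm ds\le C\beta^{1/2}\ell_t^4 .\tag{4.10}$$

Put
$$\mathcal U=\int_t^1\|\alpha_s\mathsf u_s\|_2^2\,\frac{\mathrm ds}{\sigma_s},$$
and define $\mathcal V,\mathcal Z$ in the same way from $\mathsf v,\mathsf z$. All three are finite. Let $\mathsf w$ be any of $\mathsf u,\mathsf v,\mathsf z$, let $a\ge0$, and let $0<\kappa\le1$. Distinguishing whether $a\le\kappa|\alpha|$, we get from (4.7) that
$$a^2\mathsf w^2\le\kappa^2\alpha^2\mathsf w^2+C_\kappa\beta^2(a^4+e^4).\tag{4.11}$$

Square (4.3) and (4.4), multiply by $\alpha_s(x)^2$, sum over $x$, take expectations and integrate in $s$. We use the following three facts.

- We have $|\alpha_s(x)|\le|\alpha_{s'}(z)|+e^{\gamma\rho(x,z)}d_s(x)$. So (4.11) with $\kappa=1$ moves the weight to $(s',z)$. The map $s\mapsto s'$ preserves $\mathrm ds/\sigma_s$, and Lemma 4.3 bounds the errors.
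- Where $e_s\ge c\,\delta|\alpha_s|$, we cannot use (4.8). There (4.7) gives $\alpha_s^2\mathsf v_s^2\le C_\delta\beta^2e_s^4$, and Lemma 4.3 applies again.
- The times with $s'>1$ or $\sigma_s<4^{-n}/\delta$ have measure at most $C_{K,\delta}$. By (4.7), they contribute at most $C_K\beta^2\ell_t^4$.

Since $p$ and $\delta$ are determined by $K$, we obtain
$$\mathcal U\le CK^{-1}\mathcal U+C_K\mathcal V+C_K\beta^2\ell_t^4,\qquad\mathcal V\le CK^{-1/2}\mathcal V+C_K\mathcal Z+C_K\beta^2\ell_t^4 .$$

Next, write $\alpha_s(x)1=X_s/\sigma_s-(X_s/\sigma_s-\alpha_s(x))$. This gives
$$|\alpha_s|\,\mathsf z_s\le\sigma_s^{1/2}|P_sU_sX_s|+e_s\mathsf v_s .$$
By (4.10), (4.11) and Lemma 4.3,
$$\mathcal Z\le2\kappa^2\mathcal V+C_{K,\kappa}\beta^{1/2}\ell_t^4 .$$
Choose $K$ large and then $\kappa$ small. The three inequalities yield $\mathcal U\le C\beta^{1/2}\ell_t^4$.

Finally, Itô's formula, (3.1), (4.7) and (4.11) give
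$$\|M_1\|_4^4-\|M_t\|_4^4=6\int_t^1\mathbb E\sum_xM_s(x)^2\langle U_s\delta_x,\dot R_sU_s\delta_x\rangle\,\mathrm ds\le C\,\mathcal U+C\beta^2\ell_t^4 .$$
Together with (4.9) and Lemma A.1, this proves (4.1). The proof of Theorem 3.1 is complete. ∎

## 5 Application to the Dynamics

Let $t\le1$ and $f=P_tf$. Parts (a) and (c) of Theorem 3.1, with Schur's test over blocks, give
$$\|M_\infty\|_2\le C\|f\|_2/\sigma_t,\qquad\|M_\infty-M_t\|_2\le C\eta\|f\|_2/\sigma_t .\tag{5.1}$$

### 5.1 Proof of Theorem 1.1

The test function $F=\varphi(1)$ gives the upper bound. For the lower bound, we use the martingale $\mu_t^{y_t}(F)$ started at $(0,0)$:
$$\operatorname{Var}_\mu F=\mathbb E\operatorname{Var}_{\mu_1^{y_1}}F+\int_0^1\big\|\dot R_t^{1/2}\operatorname{Cov}_{\mu_t^{y_t}}(F,\varphi)\big\|_2^2\,\mathrm dt .$$
The first term is at most $2\mathcal E(F)$ by uniform convexity. By (2.10) and (5.1), the integrand is at most $C\sigma_t^{-2}\mathcal E(F)$. Since $\int_0^1\sigma_t^{-2}\mathrm dt\le4^n\le4\chi$, the theorem follows. ∎

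### 5.2 Proof of Theorem 1.3

We homogenize the Helffer–Sjöstrand operator, in the spirit of [KV86, NS97]. Theorem 3.1 enters in Steps 2 and 4.

**Step 1 – Infinite volume.** The system (1.2) on $\mathbb Z^4$ has a unique tempered strong solution [DR78, SS80]. The difference of two solutions solves a heat equation whose potential is bounded below by $\nu$. So the solution depends continuously on its data in exponentially weighted norms.

By (2.1) and (2.2), all one-site moments are bounded uniformly in $L$. Along a subsequence, the periodic stationary solutions therefore converge to a stationary reversible Markov process. Its marginal $\mu_*$ is invariant under the lattice symmetries, and in particular under the translations $\Theta_x$.

By (2.2), the limiting covariance has spectral density at most $1/\omega$, so it tends to zero at infinity. The positivity of $A^{-1}$ gives
$$|\operatorname{Cov}(F,F')|\le\sum_{x,z}\|\partial_xF\|_\infty\|\partial_zF'\|_\infty G(x,z).$$
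This passes to the limit. Hence $\mu_*$ is ergodic under translations.

Let $r_\tau(x,z)=\partial\varphi_\tau(z)/\partial\varphi_0(x)$. By the Feynman–Kac formula, $0<r_\tau\le e^{|\nu_*|\tau}e^{\tau\Delta}$ entrywise. On $L^2(\mu_*)$, define
$$(e^{-\tau A_k}F)(\varphi)=\mathbb E_\varphi\sum_zr_\tau(0,z)\,e^{ikz}F(\Theta_z\varphi_\tau).$$
By reversibility, these are strongly continuous self-adjoint semigroups. Their generators satisfy
$$A_k=A_0+\sum_{|q|=1}(1-e^{ikq})\Theta_q .\tag{5.2}$$

Moreover $\langle1,e^{-\tau A_0}1\rangle$ is the limit of the torus quantity $L^{-4}\mathbb E\langle1,e^{-\tau A}1\rangle$, which is at most one. So $|\langle F,e^{-\tau A_k}F\rangle|\le\|F\|_\infty^2$ for all $\tau$ and all bounded $F$. It follows that $A_k\ge0$ for every $k$.

**Step 2 – The ground state.** On the torus, start the flow at $(0,0)$ with $f=1$, so that $M_0=\chi$. Apply (2.10) to $F=\mathcal L^{-1}\varphi(1)$ and use (5.1). This gives
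$$\|A^{-1}1\|_2^2\le\|M_\infty\|_2^2\le(1+C\eta^2)\chi^2L^4 .$$
Let $\pi_L$ be the normalized spectral measure of the field $1$ for $A$. Then $\int a^{-1}\mathrm d\pi_L=\chi$ and $\int a^{-2}\mathrm d\pi_L\le(1+C\eta^2)\chi^2$. For $a>1/\chi$, the Cauchy–Schwarz inequality gives
$$\pi_L([0,a])\ge\frac{(1-1/(a\chi))^2}{1+C\eta^2}.$$
Let $L\to\infty$ and then $a\to0$. The function $w=\lim_{\tau\to\infty}e^{-\tau A_0}1\ge0$ therefore satisfies
$$\Gamma:=\mu_*(w)=\mu_*(w^2)\ge(1+C\eta^2)^{-1}.$$
Thus $\Gamma>0$, and $\Gamma\to1$ as $\lambda\to0$. Since $A_01=\nu_*+3\lambda\varphi_0^2$ is not zero, we have $w\ne1$, and so $\Gamma<1$.

If $F\in\ker A_0$ is real, then $F_\pm\in\ker A_0$. Since $r_\tau>0$, stationarity shows that the zero set of a non-negative element of the kernel is translation invariant. It is therefore trivial. Hence $\ker A_0=\mathbb Cw$.

**Step 3 – Homogenization.** We claim that there is $D\in[0,1]$ such that
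$$e^{-\tau\varepsilon^{-2}A_{\varepsilon k}}1\longrightarrow e^{-\tau D|k|^2}w\quad\text{in }L^2(\mu_*)\tag{5.3}$$
for all $\tau>0$ and $k\in\mathbb R^4$. Here $|k|$ is the Euclidean norm.

By (5.2), $A_{\varepsilon k}=A_0+\varepsilon B_1+\varepsilon^2B_2+O(\varepsilon^3)$, where $B_1,B_2$ are bounded and $\|B_2\|\le|k|^2$. Positivity for every real $\varepsilon$ forces
$$|\langle F,B_1F\rangle|\le C_k\|A_0^{1/2}F\|\,\|F\| .$$
This has two consequences. First, $A_{\varepsilon k}\ge\frac12A_0-C_k\varepsilon^2$. Second, taking $F$ close to $w$ shows that $B_1w=A_0^{1/2}\zeta$ for some $\zeta\perp w$.

Let $F_\varepsilon=(z+\varepsilon^{-2}A_{\varepsilon k})^{-1}1$ with $z>0$. Along subsequences we have weak limits
$$F_\varepsilon\rightharpoonup aw,\qquad\varepsilon^{-1}A_0^{1/2}F_\varepsilon\rightharpoonup Y\perp w .$$
Testing the resolvent equation against $\varepsilon\psi$, for $\psi$ in the form domain, gives $Y=-a\zeta$. Testing it against $w$ gives
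$$a\big(z\Gamma+\langle w,B_2w\rangle-\|\zeta\|^2\big)=\Gamma .$$
The expression $\langle w,B_2w\rangle-\|\zeta\|^2$ is a quadratic form in $k$ with the symmetries of the lattice. We write it as $\Gamma D|k|^2$. Then $D\le1$, and $D\ge0$ because the equation is solvable for all $z>0$.

Thus $F_\varepsilon\rightharpoonup w/(z+D|k|^2)$. The functions $(z+\cdot)^{-1}$ span a dense subspace of $C_0[0,\infty)$, so (5.3) holds weakly. Using it at time $2\tau$ shows that the norms converge as well. This proves (5.3).

**Step 4 – Loss of memory.** Let $f\in C_c^\infty(\mathbb R^4)$ and $f^\varepsilon=\varepsilon^3f(\varepsilon\,\cdot)$, so that $u_\varepsilon(\tau,f)=\varphi_{\tau/\varepsilon^2}(f^\varepsilon)$. On a large torus, put
$$V=\operatorname{Var}\big(e^{-T\varepsilon^{-2}\mathcal L}\varphi(f^\varepsilon)\big),\qquad F=e^{-2T\varepsilon^{-2}\mathcal L}\varphi(f^\varepsilon).$$
Then $V=\operatorname{Cov}(F,\varphi(f^\varepsilon))$, $\operatorname{Var}F\le V$ and $\mathcal E(F)\le\varepsilon^2V/T$.

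Condition on $y_s$, where $\ell_s$ is of order $N/\varepsilon$. By (2.10), Theorem 3.1 and (3.8) with $y=h=0$,
$$V\le C_f\,\varepsilon^3\ell_s^4\,\mathcal E(F)^{1/2}+C_f(\varepsilon\ell_s)^{-1}(\operatorname{Var}F)^{1/2}.$$
Therefore
$$V^{1/2}\le C_f\big(N^4T^{-1/2}+N^{-1}\big).\tag{5.4}$$
Since $V$ is a two-time covariance, this bound passes to $\mathbb Z^4$. It shows that $V\to0$ as $T\to\infty$, uniformly in $\varepsilon$.

**Step 5 – The limit.** By the Clark–Ocone formula, for $\tau_0<\tau$,
$$\varphi_\tau(f^\varepsilon)-\mathbb E[\varphi_\tau(f^\varepsilon)\mid\varphi_{\tau_0}]=\sqrt2\sum_x\int_{\tau_0}^\tau\Psi_{\tau-s}(x;\varphi_s)\,\mathrm dW_s(x),$$
where
$$\Psi_\tau(x;\varphi)=\int_{[-\pi,\pi]^4}\widehat{f^\varepsilon}(k)\,e^{ikx}\,(e^{-\tau A_k}1)(\Theta_x\varphi)\,\frac{\mathrm dk}{(2\pi)^4}.$$
Consider time intervals of length $T/\varepsilon^2$. By Plancherel's identity, (5.3) and dominated convergence, we may replace $e^{-\tau A_k}1$ by $e^{-\tau D|k|^2}w$. The error tends to zero in $L^2$.

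Let $\widetilde\xi_\varepsilon$ be the rescaled noise $w(\Theta_x\varphi_s)\,\mathrm dW_s(x)$. Up to the error (5.4) and terms which vanish with $\varepsilon$, we have shown that $u_\varepsilon(\tau,f)$ equals
$$\sqrt2\int_{\tau-T}^\tau\big\langle e^{(\tau-s)D\Delta}f,\widetilde\xi_\varepsilon(\mathrm ds)\big\rangle .$$

By the mean ergodic theorem, the brackets of $(\xi_\varepsilon,\widetilde\xi_\varepsilon)$ converge in $L^1$ to deterministic limits. Their densities are $1$, $\mu_*(w)=\Gamma$ and $\mu_*(w^2)=\Gamma$. The martingale central limit theorem gives joint convergence to
$$\big(\xi,\ \Gamma\xi+\sqrt{\Gamma(1-\Gamma)}\,\xi'\big).$$

Comparing variances with (2.2), we find for every $T$ that
$$2\Gamma\int_0^T\!\!\int|\widehat f(k)|^2e^{-2sD|k|^2}\,\mathrm dk\,\mathrm ds\le\int\frac{|\widehat f(k)|^2}{|k|^2}\,\mathrm dk .$$
Hence $D\ge\Gamma>0$. Letting $T\to\infty$ and using (5.4) completes the proof. ∎

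## A The Convex Regime

**Lemma A.1:** *There is an absolute $c_*>0$ with the following property. Let $t\ge1$, let $y$ be arbitrary, and suppose $|f_i|\le\varpi_i$, where the functions $\log\varpi_i$ are $c_*$-Lipschitz. Then, pointwise,*
$$|\Sigma_tf_1|\le\frac{\varpi_1}{t-1/2},\qquad|T_t(f_1,f_2,\cdot)|\le\frac{C_*\sqrt\lambda}{t^{5/2}}\,\varpi_1\varpi_2,\qquad|Q_t(f_1,f_2,f_3,\cdot)|\le\frac{C_*\lambda}{t^4}\,\varpi_1\varpi_2\varpi_3 .$$
*For the flow started at $s\in[1,2]$ with source $f_1$, the limit $M_\infty$ exists, and for $t\ge s$*
$$\|M_\infty(x)-M_t(x)\|_{L^4}\le C_*\sqrt\lambda\,\varpi_1(x)/t .$$
*In particular, $|Q_1(f^{\otimes4})|\le C_*\lambda\|f\|_4^4$ and $\|M_\infty-M_1\|_4\le C_*\sqrt\lambda\,\|X_1\|_4$.*

*Proof.* Run the Langevin dynamics of $\mu_t^y$ from the zero configuration. Let $\mathcal R$ be the inverse of $\partial_\tau-\Delta+\nu+t+3\lambda\varphi^2$ with zero initial data. The derivatives of the solution with respect to $y$, in the directions $f_i$, are
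$$\varphi^{(i)}=\mathcal Rf_i,\qquad\varphi^{(ij)}=-6\lambda\mathcal R\big[\varphi\,\varphi^{(i)}\varphi^{(j)}\big],$$
$$\varphi^{(123)}=-6\lambda\mathcal R\Big[\varphi^{(1)}\varphi^{(2)}\varphi^{(3)}+\varphi\sum_{\rm cyclic}\varphi^{(i)}\varphi^{(jk)}\Big].$$

Choose $c_*$ so that every product $\varpi$ of at most three weights satisfies $\Delta\varpi\le\varpi/4$. The maximum principle then gives
$$\mathcal R\big[(t-\tfrac12+3\lambda\varphi^2)\varpi\big]\le\varpi .$$
Also $\lambda|\varphi|\le C_*\sqrt{\lambda/t}\,(t-\frac12+3\lambda\varphi^2)$. Hence the three derivatives obey the three stated bounds, pathwise and uniformly in $\tau$. Since $\mathbb E\varphi_\tau\to m_t(y)$ for every $y$, the bounds pass to the derivatives of $m_t$.

The first bound gives $|X_t|\le2t\,\varpi_1$. By (2.6) and the second bound, the bracket of $M(x)$ grows at rate at most $C_*\lambda t^{-3}\varpi_1(x)^2$. This proves the martingale estimate.

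For the last two claims, take $\varpi(x)=\max_z|f_z|e^{-c_*|x-z|}$, which satisfies $\|\varpi\|_4\le C_*\|f\|_4$. ∎

## References

[Aiz82] M. Aizenman, *Geometric analysis of $\varphi^4$ fields and Ising models*, Comm. Math. Phys. 86 (1982).

[ADC21] M. Aizenman, H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. of Math. 194 (2021).

[AG83] M. Aizenman, R. Graham, *On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions*, Nucl. Phys. B 225 (1983).

[BB20] R. Bauerschmidt, T. Bodineau, *Spectral gap critical exponent for Glauber dynamics of hierarchical spin models*, Comm. Math. Phys. 373 (2020).

[BBD24] R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, Probab. Surv. 21 (2024).

[BBS14] R. Bauerschmidt, D. Brydges, G. Slade, *Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model*, J. Stat. Phys. 157 (2014).

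[BD24] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures*, Comm. Pure Appl. Math. 77 (2024), arXiv:2202.02295.

[CGT24] G. Cannizzaro, M. Gubinelli, F. Toninelli, *Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$*, arXiv:2304.05730.

[CMT25] G. Cannizzaro, Q. Moulard, F. Toninelli, *Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension*, arXiv:2501.00344.

[CSZ20] F. Caravenna, R. Sun, N. Zygouras, *The two-dimensional KPZ equation in the entire subcritical regime*, Ann. Probab. 48 (2020).

[CSZ24] F. Caravenna, R. Sun, N. Zygouras, *The critical 2d stochastic heat flow and related models*, arXiv:2412.10311.

[DD03] G. Da Prato, A. Debussche, *Strong solutions to the stochastic quantization equations*, Ann. Probab. 31 (2003).

[DDRZ20] C. Dappiaggi, N. Drago, P. Rinaldi, L. Zambotti, *A microlocal approach to renormalization in stochastic PDEs*, arXiv:2009.07640.

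[DR78] H. Doss, G. Royer, *Processus de diffusion associé aux mesures de Gibbs sur $\mathbb R^{\mathbb Z^d}$*, Z. Wahrsch. Verw. Gebiete 46 (1978).

[DS26] Y. Deng, H. Shen, *The four-dimensional Anderson model: a case study for critical SPDEs*, arXiv:2607.10105.

[DSS23] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023).

[Eld13] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[Frö82] J. Fröhlich, *On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions*, Nucl. Phys. B 200 (1982).

[FSS76] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976).

[GIP15] M. Gubinelli, P. Imkeller, N. Perkowski, *Paracontrolled distributions and singular PDEs*, Forum Math. Pi 3 (2015).

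[GK85] K. Gawędzki, A. Kupiainen, *Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model*, Comm. Math. Phys. 99 (1985).

[GR26] S. Gabriel, T. Rosati, *Fluctuations in the weakly coupled 4D Anderson Hamiltonian*, arXiv:2602.22509.

[Hai14] M. Hairer, *A theory of regularity structures*, Invent. Math. 198 (2014).

[HH77] P. Hohenberg, B. Halperin, *Theory of dynamic critical phenomena*, Rev. Mod. Phys. 49 (1977).

[HS94] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).

[HT87] T. Hara, H. Tasaki, *A rigorous control of logarithmic corrections in four-dimensional $\varphi^4$ spin systems II*, J. Stat. Phys. 47 (1987).

[KV86] C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).

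[MS24] D. Mikulincer, Y. Shenfeld, *The Brownian transport map*, Probab. Theory Related Fields 190 (2024).

[NS97] A. Naddaf, T. Spencer, *On homogenization and scaling limit of some gradient perturbations of a massless free field*, Comm. Math. Phys. 183 (1997).

[PW81] G. Parisi, Y.-S. Wu, *Perturbation theory without gauge fixing*, Sci. Sinica 24 (1981).

[SS80] T. Shiga, A. Shimizu, *Infinite dimensional stochastic differential equations and their applications*, J. Math. Kyoto Univ. 20 (1980).
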